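\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Lists of Size $a$ on One Side\\ Need $\Delta^{1/a+o(1)}$ Colors on the Other}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  A bipartite graph is $(a,k)$-choosable if it can be properly colored
  from any lists of size $a$ on one side and size $k$ on the other.
  Alon, Cambie and Kang asked how large $k$ must be in terms of $a$
  and the maximum degree $\Delta$. Complete bipartite graphs need
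  about $\Delta^{1/a}$ colors, but for general graphs the known upper
  bounds have order $\Delta/\ln\Delta$. We prove that
  $k=\Delta^{1/a+o(1)}$ always suffices, and that for every fixed
  $a\geq 2$ some graphs need
  $\Delta^{1/a}e^{\Omega(\sqrt{\ln\Delta})}$ colors. Thus the exponent
  conjectured by Alon, Cambie and Kang is correct, and the
  conjectured logarithmic factor is too small.
\end{abstract}

\section{Introduction}

In list coloring, each vertex $v$ of a finite graph has a set $L(v)$
of colors, its \emph{list}. We want to give each vertex a color from
its list so that adjacent vertices get different colors. A bipartite
graph with parts $A$ and $B$ is \emph{$(a,k)$-choosable} if this is
possible whenever the lists in $A$ have size $a$ and the lists in $B$
have size $k$. If $a$ is small, a vertex of $A$ is easily blocked,
since $a$ of its neighbors can use up its whole list. How long must
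the lists in $B$ be to make up for this?

To make the question precise, we define
\[
\ch_a(\Delta):=\min\{k \mid \text{every bipartite graph of maximum degree}
\leq\Delta \text{ is } (a,k)\text{-choosable}\}\,.
\]
Coloring $A$ first shows $\ch_a(\Delta)\leq\Delta+1$. Alon, Cambie and
Kang~\cite{ACK} introduced the problem. They proved
$\ch_2(\Delta)\leq(1+o(1))\Delta/\log_4\Delta$, and showed that for
fixed $a\geq2$ the complete bipartite graph $K_{\Delta,\Delta}$ needs
$k=\Theta\big((\Delta/\ln\Delta)^{1/a}\ln\Delta\big)$. They
conjectured~\cite[Conjecture 7(iii)]{ACK} that no graph is
substantially worse:
\begin{equation}\label{conj}
\ch_a(\Delta)=O\big((\Delta/\ln\Delta)^{1/a}\ln\Delta\big)\,.
\end{equation}
Even for $a=2$, this left the exponent of $\Delta$ anywhere between
$\frac12$ and $1$. We determine the exponent for every $a$, and we
disprove (\ref{conj}) for every fixed $a\geq 2$.

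\begin{theorem}\label{main}
  \begin{itemize}
  \item[(i)] For every $\eps>0$ and all $\Delta\geq\Delta_0(\eps)$ the
    following holds. If a bipartite graph has maximum degree at most
    $\Delta$, and the degrees in $B$ are at most $\Delta_B$, where
    $1\leq\Delta_B\leq\Delta$, then it is $(a,k)$-choosable whenever
    $k\geq\Delta_B^{1/a}\Delta^{\eps}$.
  \item[(ii)] For every $a\geq2$ and all sufficiently large $\Delta$,
    \[
    \ch_a(\Delta)>\Delta^{1/a}\exp\Big(\frac{\sqrt{\ln\Delta}}{10a^2}\Big)\,.
    \]
  \end{itemize}
  In particular, $\ch_a(\Delta)=\Delta^{1/a+o(1)}$ for every fixed $a\geq 2$.
\end{theorem}

The term $\Delta_B^{1/a}$ in (i) is necessary already for complete
bipartite graphs~\cite[Proposition~5]{ACK}. Part (i) also proves
another part of the same conjecture~\cite[Conjecture 7(i)]{ACK}.

\begin{corollary}
  For every $\eps>0$ and all sufficiently large $\Delta_A$ and
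  $\Delta_B$, every bipartite graph with degrees at most $\Delta_A$ in
  $A$ and at most $\Delta_B$ in $B$ is
  $(\lceil\Delta_A^\eps\rceil,\lceil\Delta_B^\eps\rceil)$-choosable.
\end{corollary}

Indeed, by~\cite[Corollary 8]{ACK} it is enough to prove this for all
$\eps$ when $\Delta_A=\Delta_B$, and that case is
Theorem~\ref{main}(i) applied with $\eps/2$.

The upper bound combines two tools. The first is a substitute for the
Lov\'asz Local Lemma when the randomness is shared by all vertices. We
prove it by minimizing an eigenvalue. The second is a family of
digraphs that was constructed to study approximate Nash
equilibria~\cite{AHLNVW}. The lower bound is a probabilistic
construction.

\subsection*{Related Work}

Erd\H{o}s, Rubin and Taylor~\cite{ERT} showed that
$K_{\Delta,\Delta}$ needs lists of size $(1+o(1))\log_2\Delta$ when
all lists have the same size. Alon and Krivelevich~\cite{AK}
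conjectured that $O(\ln\Delta)$ colors suffice for every bipartite
graph of maximum degree $\Delta$. The published upper bounds that we
know of all have order $\Delta/\ln\Delta$; see Molloy~\cite{Molloy}
and Bradshaw, Mohar and Stacho~\cite{BMS}. Recently, Yu and
Yu~\cite{YY} disproved the conjecture with graphs that need
$\Omega(\ln^2\Delta/(\ln\ln\Delta)^3)$ colors. This refutes
(\ref{conj}) when $a$ is allowed to grow with $\Delta$, but says
nothing about constant $a$. Zhu~\cite{Zhu} studied unequal list sizes
further for complete bipartite graphs, and unified the conjectures
of~\cite{ACK}.

Our eigenvalue argument borrows two ideas from other fields. Summing a
second variation over all coordinate directions is a classical way to
show that harmonic maps into spheres are unstable~\cite{Leung}, and
Karpukhin~\cite{Karpukhin} combines it with counting low
eigenfunctions. Cancelling the harmful terms of a potential by passing
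to a subspace of small codimension is common in discrepancy
theory~\cite{LRR,PV}. We use no results from these papers.

\section{A First Attempt}

We start with the argument of~\cite{ACK} for $K_{\Delta,\Delta}$. It
fails for general graphs in two ways, and each failure suggests one of
our tools. Reserve every color for $B$ independently with probability
$p\approx\Delta^{-1/a}$. A vertex of $A$ is in trouble only if its
whole list is reserved, which happens to about $\Delta p^a\approx1$
vertices. A vertex of $B$ has about $pk$ reserved colors. If $k$ is
somewhat larger than $\Delta^{1/a}$, it can therefore afford to lose
one color to each troubled vertex.

In any graph of maximum degree $\Delta$, a single vertex sees the same
picture. However, there are too many vertices for a union bound. The
Local Lemma does not apply either, because one color can lie in
arbitrarily many lists. We could let the vertices of $B$ choose
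independently instead, but then a given color may appear in a given
neighborhood with probability about $\Delta/k$, if this is below $1$,
which is far more than $1/k$.

\begin{quotation}
  {\em Question:} Can the vertices choose their colors so that, in
  every neighborhood, the choices look as if they came from one common
  random set of density about $1/k$?
\end{quotation}

They can, as long as we only want to exclude very unlikely patterns.
We measure unlikeliness as in Talagrand's notion of a $p$-small
family~\cite{Talagrand}.

\begin{theorem}\label{selection}
  For every $\delta\in(0,1)$ there is a $C>0$ such that the following
  holds for every $r$ and all $D\geq D_0(\delta,r)$. Let $\Gamma$ be a
  bipartite graph with parts $V,W$ and maximum degree at most $D$. Let
  every $v\in V$ have a list $L(v)$ of $k\leq D$ colors, and put
  $p=D^\delta/k$. Let every $w\in W$ have a family $\T_w$ of sets of
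  at most $r$ colors with
  \[
  \sum_{T\in\T_w}p^{|T|}\leq D^{-C}\,.
  \]
  Then we can choose colors $\gamma(v)\in L(v)$ such that, for every
  $w\in W$, the set of colors chosen by the neighbors of $w$ contains
  no member of $\T_w$.
\end{theorem}

With $p=D/k$, this would follow from the Local Lemma. It will be
important that $C$ does not depend on $r$.

The second failure is more subtle. A vertex $b\in B$ can have many
troubled neighbors whose lists share a color, and this is not unlikely
enough to be excluded. We can only ensure that a few colors, the
\emph{hubs} of $b$, meet all these lists. Then $b$ would like its
troubled neighbors to use hubs, but they have other neighbors with
other wishes. We could rank the colors and let each troubled vertex
take its lowest one. Then $b$ is safe if its color outranks all its
hubs. Unfortunately, a hub may be at the top of the ranking.

\begin{quotation}
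  {\em Question:} Is there a ``ranking'' in which every small set is
  outranked by some element, and yet every set of $a$ elements has a
  lowest member?
\end{quotation}

Anbalagan, Huang, Lovett, Norin, Vetta and Wu found such rankings,
using a theorem of Haight~\cite{Haight} from additive number theory.

\begin{theorem}[{\cite[Theorem 4.4]{AHLNVW}}]\label{digraph}
  For all positive integers $a$ and $s$ there is a finite digraph with
  no directed cycle of length at most $a$, in which for every set of at
  most $s$ vertices some vertex has an arc to all of them.
\end{theorem}

These two theorems give the upper bound. The second obstacle cannot be
removed for free, and it is the source of the lower bound.

\section{Proofs}

We write $t_+=\max\{t,0\}$ and $t_-=\max\{-t,0\}$. For a nonnegative
vector $f$, we write $|f|$ for the sum of its coordinates. The
Euclidean norm is $\|\cdot\|$.

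\subsection{Proof of Theorem~\ref{selection}}

If $k\leq D^\delta$, then $p\geq1$ and all families are empty, so
assume $k>D^\delta$. We may also assume that $\Gamma$ is connected and
has an edge, and that every set in every family is contained in the
union $\Omega$ of the lists. Put $\ell=\ln D$ and
\[
\eta=\frac\delta5\,,\quad \beta=\frac8\eta\,,\quad q=\frac{21}\eta\,,\quad
\mu=\Big(\frac{\eta}{10^4q}\Big)^2,\quad \alpha=\frac{\eta\mu}{10^5q}\,,\quad
C=\frac3\alpha\,.
\]
In this subsection and in the appendix, $D$ is large, and $o(1)$ refers
to $D\to\infty$ with $\delta$ and $r$ fixed. It is uniform in
everything else.

We replace the choice of a color by real \emph{heights}. Every $v\in
V$ has a height $x_{v,c}$ for each $c\in L(v)$, and every $w\in W$ has
a height $y_{w,c}$ for each $c\in\Omega$. We want $v$ to have a high
color, $w$ to have no high set in $\T_w$, and $y_{w,c}$ to be not much
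below $x_{v,c}$ when $vw$ is an edge. Each wish gets a penalty. The
penalties are built from the three $C^2$ functions
\[
\psi(t)=\exp\Big(-\frac{\eta\,t_-^3}{4(1+t_-)}\Big),\qquad
\theta(t)=1+\frac{\cosh t-1}{\ell}\,,\qquad
\chi(t)=\Big(\frac{t_+}{\ell}\Big)^{\ell}.
\]
Here $\psi$ is a smooth step. It is nondecreasing, equals $1$ on
$[0,\infty)$, and satisfies $\psi(t)\leq e^{-\eta t^2/8}$ for
$t\leq-1$. Let $H^*=(\ln k-2\eta\ell)/(1+\eta)$, so that
$0<H^*\leq\ell$.

\begin{definition}
  Let $H\in[0,H^*]$. For $v\in V$ and $h\in[0,H]$ put
  \[
  S_v(h)=\sum_{c\in L(v)}\psi(x_{v,c}-h)\,,\qquad
  U_v(h)=\ln k-\eta\ell-(1+\eta)h-\ln S_v(h)\,.
  \]
  The three \emph{penalties} of an edge $vw$ are
  \begin{align*}
    F_v&=1+\int_0^He^{\beta U_v(h)}\,dh\,,\\
    G_w&=\Big(1+D^C\sum_{T\in\T_w}p^{|T|}\prod_{c\in T}\theta(y_{w,c})\Big)^{\alpha},\\
    P_{vw}&=1+\sum_{c\in L(v)}\chi\big(q(x_{v,c}-y_{w,c})\big)\,.
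  \end{align*}
  Let $M$ be the symmetric matrix on $V\cup W$ with
  $M_{vw}=F_vG_wP_{vw}$ on the edges of $\Gamma$ and $0$ elsewhere.
  Let $\rho$ be its largest eigenvalue, and let $\Lambda(H)$ be the
  minimum of $\ln\rho$ over all real heights.
\end{definition}

Thus $S_v(h)$ is a smoothed count of the colors of height at least $h$,
and $U_v(h)$ measures how far this count falls short of a target. All
three penalties lie between $1$ and $\rho$.

Moving every height to the nearest point of $[0,H]$ increases no
penalty. Hence the minimum exists and is attained with all heights in
$[0,H]$. Since we may minimize over the fixed box with sides $[0,H^*]$,
the function $\Lambda$ is continuous. For $H=0$ and all heights zero,
$\rho\leq2^\alpha D$, so $\Lambda(0)\leq2\ell$. The main work is to
show that $\Lambda$ cannot leave this range.

\begin{lemma}\label{gap}
  If $\Lambda(H)\leq3\ell$, then $\Lambda(H)\leq2\ell$.
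\end{lemma}

Until this lemma is proved, we fix $H$ with $\Lambda(H)\leq3\ell$ and
minimizing heights in $[0,H]$. They minimize $\rho$ over all real
heights, so we may vary them in any direction. Define vectors in
$\R^\Omega$, with zeros where there is no variable, by
\[
f_v=-\nabla_x\ln F_v\,,\qquad g_w=\nabla_y\ln G_w\,,\qquad
j_{vw}=\nabla_x\ln P_{vw}=-\nabla_y\ln P_{vw}\,.
\]
The next lemma collects what we need to know about the penalties. Its
proof is calculus, and we give it in the appendix.

\begin{lemma}\label{local}
  For every edge $vw$ the following hold.
  \begin{itemize}
  \item[(i)] $S_v(h)\geq D^{\eta/2}$ for all $h\in[0,H]$.
  \item[(ii)] All coordinates of $f_v$ and $g_w$ lie in $[0,\alpha]$.
    The vector $j_{vw}$ is nonnegative, and $|j_{vw}|\leq3q$.
  \item[(iii)] $\nabla^2\ln F_v$ has operator norm $o(1)$ and trace at
    most $-(1+\frac\eta2)|f_v|+o(1)$.
  \item[(iv)] $\nabla^2\ln G_w$ is positive semidefinite and has trace
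    at most $|g_w|+o(1)$.
  \item[(v)] As a function of $x_v-y_w$, $\ln P_{vw}$ has Hessian at
    most $J_{vw}$, a nonnegative diagonal matrix of trace at most
    $8q^2$.
  \item[(vi)] $\ln M_{vw}\leq3+6\ell\,(|f_v|+|g_w|+|j_{vw}|)$.
  \end{itemize}
\end{lemma}

The difference between $1+\frac\eta2$ in (iii) and $1$ in (iv) drives
the proof. To use it, we need the first two derivatives of $\rho$.

Since $\Gamma$ is connected, $\rho$ is a simple eigenvalue with a
positive unit eigenvector $z$. The matrix
$\Pi(u,u')=M_{uu'}z(u')/(\rho z(u))$ defines a reversible Markov chain
with stationary distribution $\pi=z^2$. Let $(X,Y)$ be one step of the
stationary chain. From now on, $v\in V$ and $w\in W$ denote the two
ends of this random edge. For any function $\varphi$ on the vertices,
\begin{equation}\label{dirichlet}
\E(\varphi(X)-\varphi(Y))^2=2\langle\varphi,(I-\Pi)\varphi\rangle\,,
\end{equation}
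where the inner product is that of $L^2(\pi)$.

A \emph{direction} $\xi$ assigns a vector $\xi_u\in\R^\Omega$ to every
vertex $u$. We move $x_{v,c}$ at speed $\xi_{v,c}$ and $y_{w,c}$ at
speed $\xi_{w,c}$. Let $\dot m_\xi$ and $\ddot m_\xi$ be the first two
derivatives of $\ln M_{vw}$ at time zero. Then
\[
\dot m_\xi=-f_v\cdot\xi_v+g_w\cdot\xi_w+j_{vw}\cdot(\xi_v-\xi_w)\,.
\]
The derivative of $\ln\rho$ is $z^{\top}\dot Mz/\rho=\E\,\dot m_\xi$.
It vanishes for every $\xi$, and therefore
\begin{equation}\label{balance}
f_v=\E[\,j_{vw}\mid v\,]\,,\qquad g_w=\E[\,j_{vw}\mid w\,]\,.
\end{equation}
In particular, $|f_v|$ and $|g_w|$ are at most $3q$.

Let $\varphi_1,\dots,\varphi_n$ be orthonormal eigenfunctions of
$I-\Pi$ that span all eigenspaces with eigenvalue at most $\mu$. The
constants lie in this span, so $n\geq1$. Write $\bar m_\xi(u)=\E[\dot
m_\xi\mid X=u]$.

\begin{lemma}\label{second}
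  If $\bar m_\xi$ is orthogonal to $\varphi_1,\dots,\varphi_n$, then
  \[
  \E\,\ddot m_\xi+2\,\E\,\dot m_\xi^2+\frac4\mu\,\E\,\bar m_\xi(X)^2\geq0\,.
  \]
\end{lemma}

\begin{proof}
  Solve $(I-\Pi)\zeta=\bar m_\xi$ in the orthogonal complement of the
  $\varphi_i$. By (\ref{dirichlet}),
  \[
  \E(\zeta(X)-\zeta(Y))^2=2\langle\zeta,\bar m_\xi\rangle\leq\frac2\mu\,\E\,\bar m_\xi(X)^2\,.
  \]
  Put $m^*=\dot m_\xi+\zeta(Y)-\zeta(X)$. Then $\E[m^*\mid X]=0$.
  Conjugating by the diagonal matrix $ze^{t\zeta}$ shows that the
  matrix at time $t$ is similar to $\rho$ times the matrix with entries
  \[
  \Pi(u,u')\exp\big(tm^*+\tfrac{t^2}2\ddot m_\xi+o(t^2)\big)\,,
  \]
  where $m^*$ and $\ddot m_\xi$ are evaluated at $(u,u')$, and
  $o(t^2)$ refers to $t\to0$. Row $u$ of this matrix has sum
  $1+\frac{t^2}2\E[\ddot m_\xi+(m^*)^2\mid X=u]+o(t^2)$. Its largest
  eigenvalue is the average of the row sums under its left Perron
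  vector, which tends to $\pi$ as $t\to0$. By minimality, this
  eigenvalue is at least $1$. Hence $\E[\ddot m_\xi+(m^*)^2]\geq0$. Now
  use $(m^*)^2\leq2\dot m_\xi^2+2(\zeta(X)-\zeta(Y))^2$.
\end{proof}

We will average with the weight $\omega=\frac1n\sum_i\varphi_i^2$. It
satisfies $\E\,\omega(X)=1$, that is,
$\E\,\omega(v)+\E\,\omega(w)=2$. By (\ref{dirichlet}) and
Cauchy--Schwarz,
\begin{equation}\label{slow}
\E(\varphi_i(v)-\varphi_i(w))^2\leq2\mu\,,\qquad
\E\,|\omega(v)-\omega(w)|\leq3\sqrt\mu\,.
\end{equation}
So for a quantity in $[0,3q]$, changing the weight from $\omega(v)$ to
$\omega(w)$ changes the average by at most $9q\sqrt\mu$. Put
$\tau=\E[\omega(v)|j_{vw}|]$. By (\ref{balance}),
\begin{equation}\label{tau}
\E[\omega(v)|f_v|]=\tau\,,\qquad
\E[\omega(w)|g_w|]=\E[\omega(w)|j_{vw}|]\leq\tau+9q\sqrt\mu\,.
\end{equation}

\begin{lemma}\label{small}
  $\tau\leq\frac1{100}$.
\end{lemma}

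\begin{proof}
  Let $e_c$ be the unit vector of color $c$. Consider the space of
  directions spanned by the $\varphi_ie_c$, for $i\leq n$ and
  $c\in\Omega$. These form an orthonormal basis for the norm
  $(\E\|\xi_X\|^2)^{1/2}$. On this space define the quadratic form
  \begin{align*}
  Q(\xi)={}&\E\big[\xi_v^{\top}(\nabla^2\ln F_v)\xi_v\big]
  +\E\big[\xi_w^{\top}(\nabla^2\ln G_w)\xi_w\big]\\
  &+\E\big[(\xi_v-\xi_w)^{\top}J_{vw}(\xi_v-\xi_w)\big]
  +2\,\E\,\dot m_\xi^2+\frac4\mu\,\E\,\bar m_\xi(X)^2\,.
  \end{align*}
  By Lemmas~\ref{local}(v) and~\ref{second}, $Q$ is nonnegative on a
  subspace of codimension at most $n$. So it has at most $n$ negative
  eigenvalues. The first term of $Q$ has operator norm $o(1)$ and the
  other four are nonnegative, so every eigenvalue is at least $-o(1)$.
  Hence $\frac1n\tr Q\geq-o(1)$.

  We now bound the contribution of each term to
  $\frac1n\tr Q=\frac1n\sum_{i,c}Q(\varphi_ie_c)$. By
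  Lemma~\ref{local}(iii)--(v), (\ref{slow}) and (\ref{tau}), the first
  three terms contribute at most
  \[
  -(1+\tfrac\eta2)\tau+(\tau+9q\sqrt\mu)+16q^2\mu+o(1)\,.
  \]
  For $\xi=\varphi_ie_c$ we have
  \begin{equation}\label{three}
  \dot m_\xi=-f_{v,c}\,\varphi_i(v)+g_{w,c}\,\varphi_i(w)
  +j_{vw,c}\,(\varphi_i(v)-\varphi_i(w))\,.
  \end{equation}
  By Lemma~\ref{local}(ii), $\|f_v\|^2$ and $\|g_w\|^2$ are at most
  $3\alpha q$, and $\|j_{vw}\|^2\leq9q^2$. So the fourth term
  contributes at most $2\cdot3\,(6\alpha q+18q^2\mu)$.

  In the fifth term, we treat the first two summands of (\ref{three})
  in the same way, using Jensen's inequality. For the last summand,
  (\ref{balance}) gives $\E[j_{vw,c}\mid X]\leq\alpha$, so by
  Cauchy--Schwarz
  \[
  \E\big[j_{vw,c}(\varphi_i(v)-\varphi_i(w))\mid X\big]^2
  \leq\alpha\,\E\big[j_{vw,c}(\varphi_i(v)-\varphi_i(w))^2\mid X\big]\,.
  \]
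  Summed over $c$, the right side has mean at most $6\alpha q\mu$. So
  the fifth term contributes at most $\frac4\mu\cdot3\,(6\alpha
  q+6\alpha q\mu)$. Altogether,
  \[
  \frac\eta2\,\tau\leq9q\sqrt\mu+124q^2\mu+\frac{180\alpha q}{\mu}+o(1)
  \leq0.003\,\eta+o(1)\,.\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gap}]
  By the definition of $\Pi$,
  \[
  \ln\rho=\ln M_{XY}+\ln\frac{z(Y)}{z(X)}-\ln\Pi(X,Y)\,.
  \]
  Multiply by $\omega(X)$ and take expectations. The left side becomes
  $\Lambda(H)$.

  Given $X$, the last term averages to the entropy of a distribution
  on at most $D$ points. So it contributes at most $\ell$.

  The middle term is antisymmetric in $X$ and $Y$. Its absolute value
  is at most $\ln\rho\leq3\ell$, because $M_{XY}\geq1$ and $\Pi\leq1$.
  By (\ref{slow}), it contributes at most
  $\frac12\cdot3\sqrt\mu\cdot3\ell\leq0.01\ell$.

  The first term contributes
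  $\frac12\E[(\omega(v)+\omega(w))\ln M_{vw}]$. By (\ref{tau}) and the
  remark before it, each of $|f_v|$, $|g_w|$, $|j_{vw}|$ has average at
  most $\tau+18q\sqrt\mu\leq0.02$ under either weight. By
  Lemma~\ref{local}(vi), the contribution is at most $3+0.36\ell$.
  Hence $\Lambda(H)\leq3+1.37\ell\leq2\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{selection}]
  By Lemma~\ref{gap} and continuity, $\Lambda(H^*)\leq2\ell$. Take
  minimizing heights in $[0,H^*]$ for $H=H^*$. By
  Lemma~\ref{local}(i), every $v\in V$ has a color $c=\gamma(v)$ with
  $\psi(x_{v,c}-H^*)\geq1/k$. Thus
  \[
  x_{v,c}\geq H^*-O(\sqrt\ell)\geq\ln k-3\eta\ell-o(\ell)\,.
  \]
  Let $w$ be a neighbor of $v$. From $P_{vw}\leq D^3$ we get
  $x_{v,c}-y_{w,c}\leq e^3\ell/q\leq\eta\ell$. Therefore
  \[
  \theta(y_{w,c})\geq\frac{e^{y_{w,c}}}{2\ell}\geq kD^{-4\eta-o(1)}\geq\frac1p\,.
  \]
  If all colors of some $T\in\T_w$ were chosen by neighbors of $w$, we
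  would get $G_w>D^{C\alpha}=D^3$. This contradicts $G_w\leq\rho\leq D^2$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of the upper bound of Theorem~\ref{main}]
  We may assume $\eps\leq1$. It is enough to prove the statement for
  each fixed $a$, with $\Delta_0$ depending on $a$ and $\eps$. Indeed,
  if $a>\lceil2/\eps\rceil$, we shorten the lists in $A$ to size
  $\lceil2/\eps\rceil$ and use the statement for $\eps/2$. We may also
  assume $k=\lceil\Delta_B^{1/a}\Delta^\eps\rceil$.

  Let $C$ be the constant of Theorem~\ref{selection} for
  $\delta=\eps/12$, and put $t=\lceil(6C+4)/\eps\rceil$. Fix a digraph
  as in Theorem~\ref{digraph} with $s=at^2$. We call its vertices
  \emph{labels}, and write $m$ for their number. None of these
  constants depends on $\Delta$.

  For each $b\in B$, take disjoint subsets $L_1(b),\dots,L_{at}(b)$ of
  $L(b)$, each of size $k'=\lfloor k/(at)\rfloor$. Let $V$ consist of
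  the triples $(b,\lambda,i)$, where $b\in B$, $\lambda$ is a label and
  $i\leq at$. Such a triple gets the list $L_i(b)\times\{\lambda\}$, so
  it will choose a \emph{labeled color}. Let $W=B$. In $\Gamma$, join
  $(b',\lambda,i)\in V$ to $b\in W$ if $b'=b$ or if $b'$ and $b$ have a
  common neighbor in $A$. For large $\Delta$, both $k'$ and the degrees
  of $\Gamma$ are at most $D:=\Delta^3$, and $p=D^\delta/k'$ satisfies
  \[
  mp\leq\Delta_B^{-1/a}\Delta^{-\eps/2}\,.
  \]
  The family $\T_b$ contains two kinds of sets.
  \begin{itemize}
  \item[(1)] Take $t$ neighbors of $b$ with pairwise disjoint lists,
    and give each of their $at$ colors one label.
  \item[(2)] Take one color from the list of a neighbor of $b$, with
    $t$ different labels.
  \end{itemize}
  All these sets have size at most $r=at$, and
  \[
  \sum_{T\in\T_b}p^{|T|}\leq\big(\Delta_B(mp)^a\big)^t+a\Delta(mp)^t
  \leq\Delta^{2-\eps t/2}\leq D^{-C}\,.
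  \]
  Apply Theorem~\ref{selection}. Let $I(b)$ be the set of labeled
  colors chosen by the $\Gamma$-neighbors of $b$.

  Call a neighbor $u\in A$ of $b$ \emph{troubled at $b$} if every color
  of $L(u)$ occurs in $I(b)$ with some label. Take a maximal collection
  of such neighbors with pairwise disjoint lists, and call the colors
  in these lists the \emph{hubs} of $b$. Then every vertex troubled at
  $b$ has a hub of $b$ in its list. As $I(b)$ contains no set of kind
  (1), there are fewer than $at$ hubs. As it contains no set of kind
  (2), each hub occurs in $I(b)$ with fewer than $t$ labels. So there
  is a label $\lambda(b)$ with an arc to every label with which some
  hub of $b$ occurs in $I(b)$. The $at$ triples $(b,\lambda(b),i)$ have
  chosen different colors, so one of these colors is not a hub of $b$.
  We color $b$ with it.

  We claim that every $u\in A$ has a color left. Otherwise, every
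  $c\in L(u)$ is the color of some neighbor $b_c$ of $u$. For all
  $c,c'\in L(u)$, the labeled color $(c',\lambda(b_{c'}))$ lies in
  $I(b_c)$. Hence $u$ is troubled at $b_c$, and $L(u)$ contains a hub
  $c'$ of $b_c$. Then $c'\neq c$, and there is an arc from
  $\lambda(b_c)$ to $\lambda(b_{c'})$. The map $c\mapsto c'$ on the
  $a$-set $L(u)$ has a cycle. This gives a closed directed walk of
  length at most $a$, contradicting the choice of the digraph.
\end{proof}

For the lower bound, fix $a\geq2$, let $\Delta$ be large, and put
\[
R=\exp\Big(\frac{\sqrt{\ln\Delta}}{10a^2}\Big),\qquad
k=\lceil\Delta^{1/a}R\rceil\,,\qquad
d=2\Big\lfloor\frac{\Delta^{1/a}}{2R^2}\Big\rfloor,\qquad N=k^3\,.
\]
Then $d\leq k\leq2R^3d$. The colors are $1,\dots,N$. From now on,
asymptotic notation refers to $\Delta\to\infty$ with $a$ fixed.

\begin{definition}
  A \emph{rule} $\sigma$ selects an element $\sigma(e)\in e$ from every
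  $a$-set $e$ of colors. An $(a-1)$-set $T$ \emph{beats} a color
  $c\notin T$ if $\sigma(T\cup\{c\})=c$. A sequence of colors beats $c$
  if some $a-1$ of its entries form a set that beats $c$.
\end{definition}

For $a=2$, a rule is a tournament. The next lemma is a random version
of the familiar halving argument for dominating sets in
tournaments~\cite{Erdos}.

\begin{lemma}\label{beat}
  Fix any rule. Let $L$ be a uniformly random $k$-set of colors, and
  let $\mathbf{s}$ be an independent, uniformly random sequence of $d$
  colors. Then $\mathbf{s}$ beats every color of $L$ with probability
  at least $\Delta^{-0.29/a^2}$.
\end{lemma}

\begin{proof}
  We reveal $\mathbf{s}$ gradually. Let $U$ be the set of colors not
  beaten by the entries revealed so far.

  First reveal $d/2$ entries. Among any $d/2+1$ distinct colors, at
  most $a-1$ are not beaten by the sequence of the others, since among
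  any $a$ of them one is beaten by the remaining $a-1$. Comparing the
  entries with one more random color, we get by symmetry
  \[
  \frac{\E|U|}{N}\leq\frac{a-1}{d/2+1}+\frac{d^2}N\leq\frac{2a}d\,.
  \]
  So $|U|\leq4aN/d$ with probability at least $\frac12$.

  We use the other entries in $t=\lceil2a\ln(8ak/d)\rceil\leq7a\ln R$
  rounds. Each round reveals $a-1$ blocks of $\lfloor d/(2at)\rfloor$
  entries. A round \emph{succeeds} if it starts with $|U|\leq N/(2k)$,
  or if it removes at least a $\frac1{2a}$ fraction of $U$. Suppose a
  round starts with $|U|>N/(2k)$. Then each block meets $U$ with
  probability at least $d/(16atk)\geq R^{-4}$. Given that all blocks
  do, their first entries in $U$ are independent and uniform in $U$.
  By symmetry, these $a-1$ entries beat a $(1-o(1))/a$ fraction of $U$
  in expectation. So they beat at least a $\frac1{2a}$ fraction with
  probability at least $\frac1{3a}$. Thus every round succeeds with
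  probability at least $R^{-4a}$, whatever happened before.

  If all rounds succeed, then $|U|\leq N/(2k)$ at the end, and $L$
  misses $U$ with probability at least $\frac12$. The total probability
  is at least
  $\frac14R^{-4at}\geq\exp(-29a^2\ln^2R)=\Delta^{-0.29/a^2}$.
\end{proof}

\begin{proof}[Proof of the lower bound of Theorem~\ref{main}]
  Let $B$ consist of all pairs $b=(L,\mathbf{s})$, where $L$ is a
  $k$-set of colors and $\mathbf{s}$ is a sequence of $d$ colors. The
  list of $b$ is $L$. A \emph{slot} is a pair $(b,e)$, where $e$ is an
  $a$-set consisting of one color of $L$ and $a-1$ entries of
  $\mathbf{s}$. Each $b$ has at most $S:=kd^{a-1}\leq2\Delta/R$ slots.
  By symmetry, all $a$-sets $e$ lie in the same number $n_1$ of slots,
  and $n_1\geq\binom{N-1}{k-1}\geq S$. Put $n_0=\lceil n_1/S\rceil$.
  Counting slots gives
  \begin{equation}\label{count}
  n_0\binom Na\leq2|B|\,.
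  \end{equation}
  For each $a$-set $e$, the part $A$ contains a group $A_e$ of $n_0$
  vertices with list $e$. Let $\kappa=\lceil
  a\ln(6SN^{a+1})\rceil=O(\ln\Delta)$. Every slot $(b,e)$ draws
  $\kappa$ vertices of $A_e$ uniformly and independently, and we join
  $b$ to them.

  The degrees in $B$ are at most $\kappa S$. A vertex of $A$ is drawn
  at most $\kappa S$ times in expectation, and
  $|A|\leq2N^{k+d}=e^{o(S)}$. By the Chernoff bound, with probability
  $1-o(1)$ all degrees are at most $2\kappa S\leq\Delta$. With
  probability $1-o(1)$ we also have the following property.
  \begin{itemize}
  \item[($*$)] For every $e$ and every $A'\subseteq A_e$ with
    $|A'|\geq n_0/a$, fewer than $n_0$ slots $(b,e)$ draw no vertex of
    $A'$.
  \end{itemize}
  Indeed, for one $e$ this fails with probability at most
  \[
  2^{n_0}\binom{n_1}{n_0}\exp(-\kappa n_0/a)
  \leq\big(6S\exp(-\kappa/a)\big)^{n_0}\leq N^{-a-1}\,.
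  \]
  Fix a graph with maximum degree at most $\Delta$ and property ($*$),
  and suppose it has a proper coloring from its lists.

  Let $\sigma(e)$ be a most frequent color on $A_e$. This is a rule.
  Call a slot $(b,e)$ \emph{excused} if it draws no vertex of color
  $\sigma(e)$. By ($*$), every $e$ lies in fewer than $n_0$ excused
  slots. If $b=(L,\mathbf{s})$ has color $c$, and a set $T$ of entries
  of $\mathbf{s}$ beats $c$, then $(b,T\cup\{c\})$ must be excused. We
  show that there are not enough excuses for this.

  Call a color \emph{strong} if a random sequence of $a-1$ colors beats
  it with probability less than $d^{-1/2}$. Let $Q$ be the set of
  strong colors. Draw $a$ independent colors from $Q$, and consider the
  event that the first $a-1$ beat the last. Its probability is at least
  $(1-a^2/|Q|)/a$ by symmetry, and at most $d^{-1/2}(N/|Q|)^{a-1}$ by
  the definition of $Q$. Hence $|Q|/N=O(d^{-1/(2a)})$.

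  Now let $b=(L,\mathbf{s})$ be uniform in $B$, and consider three
  events.
  \begin{itemize}
  \item[(1)] Some excused slot $(b,e)$ has $e\cap Q\neq\emptyset$. At
    most an $a|Q|/N$ fraction of the $a$-sets meet $Q$. By
    (\ref{count}), the probability is at most $2a|Q|/N$.
  \item[(2)] At least $\sqrt d/(2a)$ slots of $b$ are excused. By
    (\ref{count}) and Markov's inequality, the probability is at most
    $4a/\sqrt d$.
  \item[(3)] Some $c\in L\setminus Q$ is beaten by fewer than $\sqrt
    d/(2a)$ sets of entries of $\mathbf{s}$. The sequence contains at
    least $d/a$ disjoint blocks of length $a-1$. They beat $c$
    independently, each with probability at least $d^{-1/2}$, and they
    form different sets unless $\mathbf{s}$ repeats a color. By the
    Chernoff bound, the probability is at most $k\exp(-\sqrt
    d/(8a))+d^2/N$.
  \end{itemize}
  The three probabilities sum to
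  $O(d^{-1/(2a)})=\Delta^{-1/(2a^2)+o(1)}$. By Lemma~\ref{beat}, there
  is a vertex $b$ for which none of the three events occurs and
  $\mathbf{s}$ beats every color of $L$. Let $c$ be the color of $b$.
  If $c$ is strong, then (1) occurs. If $c$ is not strong, then (2) or
  (3) occurs. This contradiction shows that the graph is not
  $(a,k)$-choosable.
\end{proof}

\section{Conclusion}

We comment on the role of the eigenfunctions $\varphi_i$. If the Markov
chain mixes quickly, the only one is the constant function. Then the
directions in Lemma~\ref{small} shift one color by the same amount at
every vertex, which corresponds to the shared randomness of our first
attempt. In general the chain can linger in many regions, and a shift
that helps one region may hurt another. Each slow eigenfunction costs
us one linear constraint, but it also provides one new direction for
every color. This is why the number of vertices never enters the
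bounds.

Theorem~\ref{main} settles the exponent, but not the lower-order
factor. Our $o(1)$ tends to zero slowly, since we need large digraphs
from Theorem~\ref{digraph}.

\begin{quotation}
  {\em Question:} Is
  $\ch_2(\Delta)=\sqrt\Delta\,e^{\Theta(\sqrt{\ln\Delta})}$?
\end{quotation}

For $a=2$ the labels may come from a random tournament, in which a set
of $s$ vertices is dominated by about a $2^{-s}$ fraction of the
vertices. A positive answer along these lines would need a version of
Theorem~\ref{selection} in which $\delta$ decreases with $D$ and $C$
grows slowly enough. Our argument also takes a global minimum of a
nonconvex function.

\begin{quotation}
  {\em Question:} Can the choice in Theorem~\ref{selection} be found in
  polynomial time?
\end{quotation}

The table shows the least $k$ that guarantees $(a,k)$-choosability, for
fixed $a\geq2$ and maximum degree $\Delta$. The first two rows omit
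constant factors.

\begin{center}
\begin{tabular}{lll}
  graphs & lower bound & upper bound\\\hline
  $K_{\Delta,\Delta}$~\cite{ACK} & $\Delta^{1/a}(\ln\Delta)^{1-1/a}$ & $\Delta^{1/a}(\ln\Delta)^{1-1/a}$\\
  all bipartite~\cite{ACK} & $\Delta^{1/a}(\ln\Delta)^{1-1/a}$ & $\Delta/\ln\Delta$\\
  all bipartite (Theorem~\ref{main}) & $\Delta^{1/a}e^{\Omega(\sqrt{\ln\Delta})}$ & $\Delta^{1/a+o(1)}$
\end{tabular}
\end{center}

\appendix

\section{Proof of Lemma~\ref{local}}

Recall that all heights lie in $[0,H]$, that $H\leq H^*\leq\ell$, and
that every penalty is at most $\rho\leq D^3$. We treat the three
penalties in turn and drop the indices $v$ and $w$.

\paragraph{The penalty $F$.}
Differentiation shows that
\[
0\leq(\ln\psi)'(t)\leq\frac\eta2\,t_-\,,\qquad
-\frac\eta2\leq(\ln\psi)''(t)\leq0\,,
\]
and that $\psi'$ and $\psi''$ are bounded in terms of $\eta$. Put
\[
\lambda(h)=\frac1{S(h)}\sum_c\psi'(x_c-h)\,.
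\]
Then $0\leq\lambda\leq\eta\ell/2$ and $U'=\lambda-(1+\eta)$, so
$|U'|\leq\ell$. Since all heights are nonnegative, $S(0)=k$ and
$U(0)=-\eta\ell$.

We claim that $U(h)\leq\eta\ell/2$ on $[0,H]$. If $H<1/\ell$, this
follows from $|U'|\leq\ell$. Otherwise, $h$ lies in a subinterval of
length $1/\ell$ on which $U\geq U(h)-1$. Then
$e^{\beta(U(h)-1)}/\ell\leq F\leq D^3$, and the claim follows from
$\beta=8/\eta$. For $h\leq H^*$ we have $\ln
k-\eta\ell-(1+\eta)h\geq\eta\ell$. Hence $\ln S(h)\geq\eta\ell/2$,
which proves (i).

By (i), the coordinates $-\psi'(x_c-h)/S(h)$ of the gradient
$\nabla U$ with respect to $x$ are $O(D^{-\eta/2})$. They are
nonpositive and sum to $-\lambda$, so $\|\nabla U\|^2=o(1)$. Let $\nu$
be the measure on $[0,H]$ with density $\beta e^{\beta U}/F$. Its total
mass is $|\nu|=\beta(F-1)/F\leq\beta$. We have
\begin{align*}
f&=-\int\nabla U\,d\nu\,,\qquad |f|=\int\lambda\,d\nu\,,\\
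\nabla^2\ln F&=\int\Big((1+\beta)\nabla U\,\nabla U^{\top}
-\operatorname{diag}\Big(\frac{\psi''(x_c-h)}{S(h)}\Big)\Big)d\nu-ff^{\top}.
\end{align*}
So the coordinates of $f$ are nonnegative and $o(1)$, and the Hessian
has operator norm $o(1)$. Since
$\psi''/\psi\geq((\ln\psi)')^2-\frac\eta2$, Jensen's inequality gives
$\sum_c\psi''(x_c-h)/S(h)\geq\lambda^2-\frac\eta2$. Thus
\begin{equation}\label{traceF}
\tr\nabla^2\ln F\leq-\int\Big(\lambda^2-\frac\eta2\Big)d\nu+o(1)\,.
\end{equation}
Next, $\int U'\,d\nu=(e^{\beta U(H)}-e^{\beta U(0)})/F\geq-D^{-8}$.
As $U'=\lambda-(1+\eta)$, this says
\begin{equation}\label{force}
|f|\geq(1+\eta)|\nu|-o(1)\,.
\end{equation}
Using $\lambda^2\geq2(1+\eta)\lambda-(1+\eta)^2$ and then
(\ref{force}), we obtain
\[
\int\Big(\lambda^2-\frac\eta2\Big)d\nu
\geq2(1+\eta)|f|-\Big((1+\eta)^2+\frac\eta2\Big)|\nu|
\geq\Big(1+\frac\eta2\Big)|f|-o(1)\,.
\]
Together with (\ref{traceF}), this proves (iii). If $F\geq2$, then
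$|\nu|\geq\beta/2$, and (\ref{force}) gives $|f|\geq1$. Hence in every
case
\begin{equation}\label{logF}
\ln F\leq1+3\ell|f|\,.
\end{equation}

\paragraph{The penalty $G$.}
The function $\theta$ is log-convex. On $[0,\infty)$ it satisfies
$0\leq\theta'\leq\theta$ and $\theta''\leq\theta'+\theta/\ell$. Write
$G=Z^\alpha$. Then $Z$ is a sum of log-convex functions, so $\ln G$ is
convex. Also $0\leq\partial_cZ\leq Z$, so the coordinates of $g$ lie in
$[0,\alpha]$. Every set in $\T_w$ has at most $r$ colors, so
\[
\tr\nabla^2\ln G\leq\frac{\alpha\tr\nabla^2Z}{Z}\leq|g|+\frac{\alpha r}\ell\,.
\]
This proves (iv). The hypothesis on $\T_w$ gives $Z(0)\leq2$, so by
convexity
\begin{equation}\label{logG}
\ln G\leq\alpha\ln2+y\cdot g\leq1+\ell|g|\,.
\end{equation}

\paragraph{The penalty $P$.}
Put $t_c=q(x_c-y_c)_+/\ell$, so that $P=1+\sum_ct_c^\ell$ and
$j_c=qt_c^{\ell-1}/P$. The Hessian of $\ln P$ is at most the Hessian of
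$P$ divided by $P$. It is therefore at most
$J=\operatorname{diag}(q^2t_c^{\ell-2}/P)$. There are $k\leq e^\ell$
colors in the sum, so H\"older's inequality gives
\[
\sum_ct_c^{\ell-i}\leq k^{i/\ell}P^{1-i/\ell}\leq e^iP\qquad(i=1,2)\,.
\]
Hence $|j|\leq3q$ and $\tr J\leq8q^2$. This completes (ii) and proves
(v). From $P\leq D^3$ we get $t_c\leq e^3\leq q$, and so
$|j|\geq(P-1)/P$. In particular, $|j|\geq\frac12$ if $P\geq2$. Hence in
every case
\begin{equation}\label{logP}
\ln P\leq1+6\ell|j|\,.
\end{equation}
Adding (\ref{logF}), (\ref{logG}) and (\ref{logP}) proves (vi). \qed

\end{document}
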